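\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Aa}{\mathbf A}
\newcommand{\Qq}{\mathbf Q}
\newcommand{\Zz}{\mathbf Z}
\newcommand{\Cc}{\mathbf C}
\newcommand{\Fq}{\mathbf F_q}
\newcommand{\rK}{\mathrm K}
\newcommand{\mcV}{\mathcal V}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Periodic twists of $\GL_n$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
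Let $\pi$ be a cuspidal representation of $\GL_n$ over $\Qq$, with $n\geq 6$ composite. We show that in the convexity range its coefficients correlate with no function of prime period $q$. Equivalently, the second moment of the twists of $L(\pi,s)$ by the characters modulo $q$ is smaller than the large sieve bound by a power of $q$. For $\GL_3\times\GL_2$ this removes every geometric hypothesis from a theorem of Lin, Michel and Sawin, at the price of a smaller saving.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper grew out of a theorem of Lin, Michel and Sawin \cite{LMS}, which we recall first.

Let $\varphi$ and $f$ be Hecke cusp forms of level one on $\GL_3$ and $\GL_2$, let $q$ be a prime, and let $V$ be smooth and supported in $[1,2]$. Extending Sharma's treatment of Dirichlet characters \cite{Sh}, these authors prove that
\begin{equation}\label{LMSbound}
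\sum_{r,m}\lambda_\varphi(r,m)\lambda_f(m)K(mr^2)V\Big(\frac{mr^2}{q^3}\Big)\ll q^{3-1/16+o(1)}
\end{equation}
when $K$ is the trace function modulo $q$ of a sheaf of bounded conductor, subject to conditions on its monodromy and its slopes. The cases of $\GL_2$ and $\GL_3$ had been treated in \cite{FKM,KLMS}.

The question makes sense in any degree and for any $K$. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_n$ over $\Qq$, with $L(\pi,s)=\sum\lambda(m)m^{-s}$. For a character $\chi$ modulo $q$ and a function $K:\Zz/q\Zz\to\Cc$, put
$$L(\pi\times\chi,s)=\sum_m\frac{\lambda(m)\chi(m)}{m^s},\quad S_V(K,X)=\sum_m\lambda(m)K(m)V\Big(\frac mX\Big),\quad \|K\|_2^2=\frac1q\sum_{a\bmod q}|K(a)|^2.$$
For $n\geq2$, the approximate functional equation and the large sieve give two essentially equivalent bounds:
\begin{equation}\label{largesieve}
\sum_{\chi\bmod q}|L(\pi\times\chi,\tfrac12)|^2\ll q^{n/2+o(1)},\qquad S_V(K,X)\ll\|K\|_2X^{1/2}q^{n/4+o(1)}.
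\end{equation}
The first contains the convexity bound. The second is trivial in the convexity range $X=q^{n/2}$. For $n=2$ neither can be improved, since $K$ may copy $\overline\lambda$ on $[q,2q[$, so some hypothesis on $K$ is necessary. Our main result is that none is needed in composite degree $n\geq6$.

\begin{theorem}\label{thmmoment}
Let $n\geq6$ be composite. There is $\delta=\delta_n>0$ such that, for every $\pi$ as above, every prime $q$ and $\operatorname{Re}s=1/2$,
$$\sum_{\chi\bmod q}|L(\pi\times\chi,s)|^2\ll_\pi|s|^{O_n(1)}q^{n/2-\delta}.$$
\end{theorem}

\begin{theorem}\label{thmK}
Under the same assumptions, for every function $K:\Zz/q\Zz\to\Cc$ and every $X\geq1$,
$$S_V(K,X)\ll_{\pi,V}\|K\|_2\,X^{1/2}q^{n/4-\delta/2}.$$
\end{theorem}

\begin{remark}
(1) For bounded $K$, Theorem \ref{thmK} saves a power as soon as $X\geq q^{n/2-\delta+\eps}$. The proof gives $\delta_n\gg n^{-4}$. The level and the archimedean type of $\pi$ are arbitrary, and the Ramanujan conjecture is not assumed.

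(2) The analogue of Theorem \ref{thmmoment} in the $t$-aspect was proved for $n=3$ by Pal \cite{Pal} and sharpened by Dasgupta, Leung and Young \cite{DLY}. In general degree, subconvex bounds for individual values are due to Nelson \cite{Ne} in the $t$-aspect, and to Hu and Nelson \cite{HN} for characters of square conductor. Theorem \ref{thmmoment} implies such a bound for prime conductor, and it saves a power on the sum of all $q-1$ terms. We know of no earlier power saving in \eqref{largesieve} for general cusp forms of any degree $n\geq4$.

(3) In \S\ref{secspecial} we deduce a power saving in \eqref{LMSbound} for all bounded $K$, and give two applications to arithmetic progressions. Our saving is much smaller than $1/16$, and we do not pass the level of distribution $2/7$ for a single progression that is discussed in \cite{LMS}. The method does not cover $n=4$ or prime $n$, for the reasons given below.
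\end{remark}

\subsection{Principle of the proof}
Write
$$n=dr,\qquad d\geq2,\quad r\geq3,\qquad k=n-r,$$
and suppose that $\lambda$ correlates with $K$ at length $X=q^{n/2}$. The $k$-th power of the sum is the inner product, over the mirabolic subgroup, of a form in $\pi$ with a Poincar\'e series $\Theta$. Cauchy--Schwarz returns exactly the trivial bound. It therefore suffices to find a property of $\Theta$ which most of the mass of the form does not share.

The coefficients of $\Theta$ are those of a packet of Eisenstein series on $\GL_k$. By Poisson summation, each Fourier mode of $\Theta$ is orthogonal to some rational vector $v$. This uses $r\geq3$. If the Whittaker function at $q$ sits at the point of the torus whose simple roots have sizes $q^{e_i}$, $e_i\in\{0,1\}$, then $v$ has height about $q^{k-\sum e_i}$. On the other hand, the period stays out of the cusp only if $X^k\geq q^{\sum ie_i}$. We take $e_i=0$ when $d\mid i$ and $e_i=1$ otherwise, so that
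\begin{equation}\label{pattern}
\sum_{i=1}^{n-1}e_i=k,\qquad\sum_{i=1}^{n-1}ie_i=\frac{kn}2.
\end{equation}
Then $v$ is short and the period is out of the cusp. This is where $n$ must be composite.

Such Whittaker functions are supplied by the unipotent representation of $\GL_n(\Fq)$ attached to a rectangular partition, which has dimension about $q^{kn/2}$. We assemble them into a vector-valued form $\Phi$. After a short amplification, each point $g$ is seen from many mirabolic subgroups, indexed by short covectors $w$. A large correlation would force a substantial part of $\Phi(g)$ to be fixed by a group of transvections $\{1+zvw\}$ for many $w$.

So many transvections either generate the unipotent radical of a mirabolic subgroup or come from an alternating form. Rankin--Selberg theory shows that the first case carries little mass. The second is excluded by the choice of vectors at a small auxiliary prime $p$.

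Several ingredients are borrowed. Products of standard $L$-functions are treated as periods against Eisenstein series in \cite{Ne,HN}, with $k=n-1$, and our vectors at $p$ are of the kind used in \cite{HN}. The amplifier goes back to \cite{DFI} and plays the same role as in \cite{LMS}. Hecke operators are used to rule out concentration of mass in \cite{BL}. The dichotomy for transvections is a quantitative form of part of McLaughlin's classification \cite{Mc}.

\section{Background on automorphic forms}

Implied constants may depend on $\pi$, and $q$ is large. A quantity is \emph{negligible} if it is $O(q^{-C})$ for a constant $C$ that may be fixed as large as we please. The letter $\ell$ denotes a prime.

\subsection{Estimates for Hecke eigenvalues}
The local parameters of $\pi$ satisfy \cite{LRS,RS}
\begin{equation}\label{LRS}
|\alpha_i(\ell)|\leq\ell^{1/2-1/(n^2+1)},
\end{equation}
and $\sum_{m\leq x}|\lambda(m)|^2\ll x$ by Rankin--Selberg theory. Rudnick and Sarnak \cite{RS} show that
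$$\sum_{\ell\leq x}\frac{|\lambda(\ell)\log\ell|^2}{\ell}\sim\frac12\log^2x$$
under their Hypothesis H, which has been proved by Jiang \cite{Ji}. Hence for each large $L_0$ there is $L\in[L_0,L_0^2]$ with
\begin{equation}\label{amplower}
\sum_{L\leq\ell<2L}|\lambda(\ell)|^2\gg L/\log L.
\end{equation}

\subsection{Whittaker functions and Poincar\'e series}
We embed $\GL_j$ in the upper left corner of $G=\GL_n$. Let $\eps_i$ and $\eps_i^*$ be the standard column and row vectors. Let $N_j\subset\GL_j$ be the upper unipotent group, $P_j$ the stabilizer of $\eps_j^*$, and $\Delta_j$ the modular character of the Borel subgroup. We put $N=N_n$ and $P=P_n$, and write $Z$ for the centre of $G$. For a column $x$ of length $j$, put $\mathrm u(x)=1+x\eps_{j+1}^*$.

The standard maximal compact subgroups are denoted by $\rK=\prod_\nu\rK_\nu$, and $\rK_\ell(m)$ is the principal congruence subgroup of level $\ell^m$. The standard character $\psi$ of $\Aa/\Qq$ defines a character of $N_j$ in the usual way.

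For a generic unitary irreducible representation of $\GL_j$ over a local field, restriction of Whittaker functions to $P_j$ is injective. Its image, the Kirillov model, contains $C_c^\infty(N_j\backslash P_j,\psi)$, and the $L^2$ norm on $N_j\backslash P_j=N_{j-1}\backslash\GL_{j-1}$ is invariant \cite{BZ,Be,Ba,Ja}. Over $\Qq_\ell$ the first two facts do not need unitarity. For unramified $\pi_\ell$, the spherical function with $W(1)=1$ has norm $\asymp1$, by \eqref{LRS}.

Give $P(\Aa)$ its right Haar measure. A \emph{band} is a subset of $[P]=P(\Qq)\backslash P(\Aa)$ of the form $|\det g|\asymp y$; it has volume $O(1)$. For $f\in C_c^\infty(N(\Aa)\backslash P(\Aa),\psi)$ put
$$\Theta_f(g)=\sum_{\gamma\in N(\Qq)\backslash P(\Qq)}f(\gamma g).$$
Integrating over $N$ one column at a time shows that $\Theta_f$ has Whittaker coefficient $f$. So for a cusp form $\varphi$ with Whittaker function $W$,
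\begin{equation}\label{parseval}
\int_{[P]}\varphi\,\overline{\Theta_f}=\int_{N(\Aa)\backslash P(\Aa)}W\overline f,\qquad\int_{[P]}|\Theta_f|^2=\int_{N(\Aa)\backslash P(\Aa)}|f|^2.
\end{equation}
Likewise $|\varphi|^2$ and $|W|^2$ have the same integral over any band.

For $e\in\Zz^j$, let $a(e)\in\GL_j(\Qq_\ell)$ be diagonal, with entries powers of $\ell$ satisfying $|a_i/a_{i+1}|=\ell^{e_i}$, where $a_{j+1}=1$. When $0\leq e_i\leq m$, let $\mcC_j(e;m)$ be the space of functions on $\GL_j(\Qq_\ell)$ which are left $(N_j,\psi)$-equivariant, right $\rK_\ell(m)$-invariant and supported on $N_ja(e)\rK_\ell$.

\subsection{Heights}
Throughout, $v$ is a column and $w$ is a row, and sums over rational $v$ or $w$ run over lines. Write $\|\cdot\|$ for the product of the local norms. For $g\in G(\Aa)$ put
$$H_g(w)=\|wg\|\,|\det g|^{-1/n},\qquad H_g(v)=\|g^{-1}v\|\,|\det g|^{1/n},\qquad\hgt(g)=\max_vH_g(v)^{-1}.$$
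Let $[G]=Z(\Aa)G(\Qq)\backslash G(\Aa)$. If $R\geq0$ is a right $\rK$-invariant function on $Z(\Aa)P(\Qq)\backslash G(\Aa)$, then
\begin{equation}\label{unfold}
\int_{[G]}\ \sum_{\gamma\in ZP(\Qq)\backslash G(\Qq)}R(\gamma g)\,dg\asymp\int_{[P]}R(g)\frac{dg}{|\det g|}.
\end{equation}
The cosets $\gamma$ correspond to the lines $w=\eps_n^*\gamma$.

\section{First reductions}

Let $\eta=c\,n^{-3}$ with $c>0$ a small absolute constant, and choose a prime $p\in[q^\eta,2q^\eta]$. Let $T$ consist of $\infty$, $p$, $q$ and the primes where $\pi$ ramifies.

\begin{proposition}\label{main}
Let $\|K\|_2=1$ and $q^{n/2}/p\leq X\leq q^{n/2}p$. Put $b(m)=K(m)V(m/X)$ for $m$ coprime to the primes in $T$, and $b(m)=0$ otherwise. Then
$$\mcS:=\sum_m\overline{b(m)}\,\frac{\lambda(m)}{\sqrt m}\ll q^{o(1)}p^{-1/(2k)}X^{1/2}.$$
The constant depends on $V$ through a fixed Sobolev norm.
\end{proposition}

This implies both theorems. Put $D_\chi(X)=\sum_{(m,T)=1}\lambda(m)\chi(m)m^{-1/2}V(m/X)$. Orthogonality gives $\sum_\chi|D_\chi(X)|^2\ll q+X$ for all $X$. By duality, the proposition gives the bound $q^{o(1)}Xp^{-1/k}$ in its range.

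The approximate functional equation \cite[Theorem 5.3]{IK} reduces $L(\pi\times\chi,s)$ to such sums and their conjugates, with $X\leq(q|s|)^{n/2+\eps}$. Separating the part of $m$ supported on $T$ costs $O(1)$, by \eqref{LRS}. For $|s|>q^\eps$ the orthogonality bound suffices. This proves Theorem \ref{thmmoment} with any $\delta<\eta/k$.

For Theorem \ref{thmK}, expand $K$ in characters on the units, and use Mellin inversion and Cauchy--Schwarz. The multiples of $q$ contribute $O(|K(0)|X^{1/2})$, which is acceptable.

\subsection{The choice of vectors}
Let $e$ be as in \eqref{pattern}. For $W\in\pi_q$ fixed by $\rK_q(1)$, let $W^\flat\in\mcC_{n-1}(e;1)$ be its restriction to $N_{n-1}a(e)\GL_{n-1}(\Zz_q)$. For a nonzero $x\in\Fq^n$, put
$$U_x=\{1+x\omega:\ \omega x=0\}\subset\GL_n(\Fq).$$
The following is proved in \S\ref{sectype}.

\begin{proposition}\label{type}
There is a $\rK_q$-stable space $\mcV_q\subset\pi_q$, fixed by $\rK_q(1)$, such that
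$$\dim\mcV_q\ll q^{kn/2},\qquad\dim\mcV_q^{U_x}\ll q^{kn/2-1},\qquad\sum_W\|W^\flat\|^2\gg q^{kn/2},$$
where $W$ runs over an orthonormal basis of $\mcV_q$.
\end{proposition}

At $p$, regard $\mcC=\mcC_{n-1}((2,\dots,2);2)$ as a subspace of the Kirillov model, and let $\mcV_p$ be the span of its $\rK_p$-translates. By Lemma \ref{local}(1) below, $\mcV_p$ is fixed by $\rK_p(2)$. Counting cosets gives $\dim\mcV_p\ll p^{n(n-1)}\asymp\dim\mcC$.

The group $\rK_p(1)$ acts on $\mcV_p$ through characters $1+pY\mapsto\psi(\operatorname{tr}(\xi Y)/p)$, with $\xi\in M_n(\mathbf F_p)$. \emph{Every $\xi$ that occurs is cyclic.} Indeed, $\mcV_p$ is generated by the element of $\mcC$ supported on $N_{n-1}a(2,\dots,2)\rK_p(2)$. The group $N(\Zz_p)$ acts on it by $x\mapsto\psi(p^{-2}\sum x_{i,i+1})$. So $\xi$ is conjugate to a matrix with nonzero entries on the subdiagonal and zeros below it.

At a ramified prime $\nu$, let $W_\nu=f_\nu\in\mcC_{n-1}(0;1)$ be equal to $1$ on the maximal compact subgroup. At infinity, fix a $\rK_\infty$-finite $W_\infty$ and $f_\infty\in C_c^\infty(N\backslash P,\psi)$ with $\langle W_\infty,f_\infty\rangle\neq0$. At these places let $\mcV_\nu$ be the $\rK_\nu$-span of $W_\nu$. Put $\mcV=\bigotimes_{\nu\in T}\mcV_\nu$, so that
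$$\dim\mcV\ll F:=p^{n(n-1)}q^{kn/2}.$$

Each $u\in\mcV$, completed by the normalized spherical functions outside $T$, gives a cusp form $\varphi_u$. Define $\Phi(g)\in\mcV$ by $\varphi_u(g)=\langle u,\Phi(g)\rangle$. Then $\Phi(g\kappa)=\kappa^{-1}\Phi(g)$ for $\kappa\in\rK$. For a rational $v$, let $\Pi_v(g)$ be the projector onto $\mcV^{U_x}$, where $x$ is the reduction of a primitive multiple of $g_q^{-1}v$.

\begin{lemma}\label{RS}
For $u\in\mcV$, the integral of $|\varphi_u|^2$ over any band is $O(\|u\|^2)$. For all $R>0$,
$$\int_{[G]}\sum_{H_g(v)\leq R}\|\Phi(g)\|^2dg\ll R^nF,\qquad\int_{[G]}\sum_{H_g(v)\leq R}\|\Pi_v(g)\Phi(g)\|^2dg\ll R^nF/q.$$
\end{lemma}

\begin{proof}
Away from $p$ and $q$ we may take $u$ in a fixed finite basis. Completing it by the spherical vectors at $p$ and $q$ gives a fixed cusp form. This is bounded, so it has mass $O(1)$ on each band. By positivity, the prime-to-$pq$ part of its Whittaker function also has mass $O(1)$ on each band. Fubini's theorem gives the first claim.

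The same holds for the forms $g\mapsto\varphi_u({}^tg^{-1})$, and this involution exchanges rows and columns. Apply \eqref{unfold}. The height condition becomes $|\det g|\geq R^{-n}$. The integrand becomes a sum of squares of such forms, over an orthonormal basis of $\mcV$ or of $\mcV^{U_{\eps_n}}$. It remains to sum over dyadic bands.
\end{proof}

\subsection{The amplified Poincar\'e series}
Choose $L$ as in \eqref{amplower} with $L_0=p^{2n}F/X^k$, and define $B$ by
$$X^kL=FB^n.$$
Then $B\geq p^2$, $L>p$ and $B,L\leq p^{O(n^2)}$.

Let $\mu=(\mu_\ell)_{\ell\notin T}$ run over families of partitions with at most $n-1$ rows, almost all empty. Put
$$t_\mu=(\ell^{\mu_\ell})_\ell\in\GL_{n-1}(\Aa^T),\qquad|\mu|=\prod_\ell\ell^{|\mu_\ell|}.$$
With one set of variables for each $\ell$, let $s_\mu$ be the product of the Schur functions $s_{\mu_\ell}$. Let $h_m$ be the product of the complete symmetric functions of degrees $\operatorname{ord}_\ell m$.

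To $\Lambda=\sum c_\mu s_\mu$ attach the function $f_\Lambda$ on $P(\Aa^T)$ which is left $\psi$-equivariant, right invariant under the maximal compact subgroup, supported on the double cosets of the $t_\mu$, and equal to $\Delta_{n-1}^{1/2}(t_\mu)c_\mu$ at $t_\mu$. By the formula for spherical Whittaker functions \cite{CS},
$$\|f_\Lambda\|^2=\sum|c_\mu|^2,\qquad\langle W^T,f_\Lambda\rangle=\sum\overline{c_\mu}\,s_\mu(\pi)|\mu|^{-1/2}.$$
We take
$$\Lambda_0=\Big(\sum_mb(m)h_m\Big)^k,\qquad\Lambda=\Lambda_0\cdot L^{-1/2}\sum_{L\leq\ell<2L}\lambda(\ell)h_\ell.$$
Only partitions with at most $k+1$ rows occur. Since $h_m(\pi)=\lambda(m)$, \eqref{amplower} gives $|\langle W^T,f_\Lambda\rangle|\gg|\mcS|^k/\log q$.

The inner product of $\prod h_{m_i}$ and $\prod h_{m_j'}$ is the number of matrices of positive integers with row products $m_i$ and column products $m'_j$ \cite[I.6]{Mac}. Hence $\|f_\Lambda\|^2\ll q^{o(1)}X^k$, by the divisor bound.

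Let $u=\bigotimes_{\nu\in T}W_\nu$, where $W_p$ and $W_q$ run over orthonormal bases of $\mcC$ and $\mcV_q$. Put $f_p=W_p$, $f_q=W_q^\flat$ and $c_u=\|f_q\|^2$. After discarding the $u$ with $c_u<1/q$, we still have $\sum_uc_u\gg F$. Let $\Theta_u$ be the Poincar\'e series of $f=f_\Lambda\otimes\bigotimes_{\nu\in T}f_\nu$. By \eqref{pattern} it is supported in a band $\mathcal B$ on which $|\det g|\asymp B^{-n}$. By \eqref{parseval},
\begin{equation}\label{period}
\Big|\int_{\mathcal B}\varphi_u\overline{\Theta_u}\Big|\gg\frac{c_u|\mcS|^k}{\log q},\qquad\int_{\mathcal B}|\Theta_u|^2\ll q^{o(1)}c_uX^k.
\end{equation}

\section{The Fourier modes of $\Theta_u$}

For a nonzero row $\omega\in\Qq^{n-1}$, let $\Theta_{u,\omega}$ be the part of $\Theta_u$ coming from those $\gamma\in N_{n-1}(\Qq)\backslash\GL_{n-1}(\Qq)$ with last row $\omega$. Then
$$\Theta_{u,\omega}(\mathrm u(x)g)=\psi(\omega x)\Theta_{u,\omega}(g),\qquad x\in\Aa^{n-1}.$$
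Put $A=C_0pL/B$, with $C_0$ a large constant. Call $\omega$ \emph{good} at $g$ if $\omega v=0$ for some nonzero $v\in\Qq^{n-1}=\ker\eps_n^*$ with $H_g(v)\leq A$. The next statement is where the periodicity of $K$ is used.

\begin{proposition}\label{modes}
For $g\in\mathcal B$, the sum of the $\Theta_{u,\omega}(g)$ over the $\omega$ that are not good is negligible.
\end{proposition}

\subsection{Local computations}
Let $\Sigma$ be an irreducible principal series of $\GL_j(\Qq_\nu)$, unitary if $\nu=\infty$. Write $W_y$ for the Whittaker function of $y\in\Sigma$. Every $f\in C_c^\infty(N_j\backslash\GL_j,\psi)$ can be written uniquely as
\begin{equation}\label{slice}
f(h)=W_{\Psi(\eps_j^*h)}(h),\qquad\Psi:\Qq_\nu^j\setminus\{0\}\to\Sigma.
\end{equation}
Namely, $\Sigma(h)\Psi(\eps_j^*h)$ is the vector whose Kirillov function is $x\mapsto f(xh)$. We extend $\Psi$ by zero and put $\widehat\Psi(y)=\int\Psi(\omega)\psi(\omega y)d\omega$.

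\begin{lemma}\label{local}
Let $\Sigma=\chi_1\times\dots\times\chi_j$ over $\Qq_\ell$, with all $\chi_i$ trivial on $1+\ell^m\Zz_\ell$, $m\geq1$. Let $0\leq e_i\leq m$ and $c_i=\sum_{i'\leq i}(m-e_{i'})$.
\begin{enumerate}
\item A vector of $\Sigma$ with Kirillov function in $\mcC_{j-1}(e_1,\dots,e_{j-1};m)$ is fixed by $\rK_\ell(m+c_{j-1})$.
\item If $f\in\mcC_j(e_1,\dots,e_j;m)$, then $\widehat\Psi$ is supported in $\|y\|\leq\ell^{c_j}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is clear for $j=1$. We show that (1) implies (2), and that (2) implies (1) for $j+1$.

The function $\Psi$ is supported on $\|\omega\|=\ell^{e_j}$, and $\Psi(\omega\kappa)=\Sigma(\kappa)^{-1}\Psi(\omega)$ for $\kappa\in\rK_\ell(m)$. By (1) its values are fixed by $\rK_\ell(m+c_{j-1})$. So $\Psi$ is constant on balls of radius $\ell^{e_j-m-c_{j-1}}=\ell^{-c_j}$, which gives (2).

Now realize $\Sigma\times\chi_{j+1}$ by induction from the lower parabolic subgroup of type $(j,1)$. Let $\phi$ be the vector supported on the open cell with $\phi(\mathrm u(y))=\widehat\Psi(y)$. By Fourier inversion, its Whittaker function at $h\in\GL_j$ is
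$$\int W_{\phi(\mathrm u(y)h)}(1)\,\psi(-y_j)\,dy=|\det h|^{1/2}W_{\Psi(\eps_j^*h)}(h).$$
This is a constant multiple of $f(h)$. In particular $\phi$ is fixed by $P_{j+1}\cap\rK_\ell(m)$.

Let $z$ be a row with $\|z\|\leq\ell^{-m-c_j}$, let $\|y\|\leq\ell^{c_j}$, and put $\tau=(1+zy)^{-1}$. Then
$$\mathrm u(y)\begin{pmatrix}1&0\\z&1\end{pmatrix}=\begin{pmatrix}1&0\\\tau z&\tau\end{pmatrix}\mathrm u(y)\begin{pmatrix}1+yz&0\\0&1\end{pmatrix},$$
with $\tau\in1+\ell^m\Zz_\ell$ and $1+yz\in\rK_\ell(m)$. By (2), these lower unipotent matrices fix $\phi$. Together with $P_{j+1}\cap\rK_\ell(m)$ and the scalars in $1+\ell^m\Zz_\ell$, they generate a group containing $\rK_\ell(m+c_j)$.
\end{proof}

Now let $\nu=\infty$, let $\Sigma$ have parameters $it=(it_1,\dots,it_j)$, and let $f$ lie in a bounded subset of $C_c^\infty(N_j\backslash\GL_j,\psi)$. Modulo the annihilator of the Whittaker functional, the Casimir elements allow one to solve for the last row of $\mathfrak{gl}_j$ (cf.\ \cite[\S2]{Ko}). So $\mathfrak{gl}_j$ acts on the Kirillov model by differential operators that are polynomial in $t$. Thus $\Psi$ is smooth and compactly supported, with all derivatives of polynomial size in $t$. For each Sobolev norm $\mathrm{Sob}$ on $\Sigma$ and each $C$, integration by parts gives
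\begin{equation}\label{arch}
\mathrm{Sob}(\widehat\Psi(y))\ll(1+|t|)^{O_C(1)}(1+\|y\|)^{-C}.
\end{equation}

\subsection{Poisson summation}
We now prove Proposition \ref{modes}. Define $f_0$ like $f$, with $\Lambda_0$ in place of $\Lambda$, and put
$$\vartheta(g)=\sum_{\gamma\in N_k(\Qq)\backslash\GL_k(\Qq)}f_0(\gamma g).$$
We claim that $\vartheta(g)$ is negligible unless
\begin{equation}\label{claim}
\|g^{-1}v\|\ll p\quad\text{for some }v\in\eps_{k+1}+\Qq^k.
\end{equation}

We may assume that $f_0(g)\neq0$. After a translation by $N(\Qq)$, we may also assume that $g$ has polynomial size, meaning that $g^{\pm1}$ have archimedean entries and denominators at most $q^{O(1)}$. By the Iwasawa decomposition,
$$g=n'\,\mathrm u(x)\,h\,g',\qquad g'=\diag(\tau1_{k+1},\tau_{k+2},\dots,\tau_{n-1},1)\,\kappa.$$
Here $n'\in N(\Aa)$ is supported in the columns beyond $k+1$, $x\in\Aa^k$, $h\in\GL_k(\Aa)$, and $\kappa\in\rK\cap\GL_{n-1}(\Aa)$. Then
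$$\vartheta(g)=\psi(n')\sum_\gamma\psi(\eps_k^*\gamma x)f_0(\gamma hg').$$

For $m$ coprime to $T$, write
$$b(m)=\sum_{\chi\bmod q}\int\widehat b(\chi,t)\chi(m)m^{it}dt,\qquad\widehat b(\chi,t)\ll_C(1+|t|)^{-C}.$$
Insert this in each of the $k$ factors of $\Lambda_0$. Let $\Sigma$ be the principal series of $\GL_k(\Aa)$ with Satake parameters $\chi_i(\ell)\ell^{it_i}$. By Cauchy's identity, $\Lambda_0$ is a superposition of the series $\sum_\mu s_\mu(\Sigma)s_\mu$.

Apply \eqref{slice} at the places of $T$. We find that $h\mapsto|\det h|^{-(r-1)/2}f_0(hg')$ is the same superposition of the functions
$$W_{\Psi(\eps_k^*h)}(h),\qquad\Psi=\bigotimes_\nu\Psi_\nu.$$
For $\ell\notin T$, $\Psi_\ell$ is the spherical vector times the indicator function of $\Zz_\ell^k$.

We may suppose the $t_i$ distinct. Then each $y\in\Sigma$ defines an Eisenstein series $E(h;y)$ with Whittaker coefficient $W_y$. If the $q$-component of $\Sigma(h)y$ has compactly supported Kirillov function, then
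\begin{equation}\label{eis}
E(h;y)=\sum_{\gamma\in N_k(\Qq)\backslash P_k(\Qq)}W_y(\gamma h).
\end{equation}
Indeed, the other terms of the Fourier expansion along $P_k$ factor through the lower derivatives of $\Sigma_q$, which kill such vectors \cite{BZ}.

We apply this at $\gamma_0h$ with $y=\Psi(\eps_k^*\gamma_0h)$, for $\gamma_0\in P_k(\Qq)\backslash\GL_k(\Qq)$. Since $\Psi_q(0)=0$, the contribution of $\Sigma$ to $\vartheta(g)$ is $\psi(n')|\det h|^{(r-1)/2}$ times
\begin{equation}\label{poisson}
\sum_{\omega\in\Qq^k}\psi(\omega x)E\big(h;\Psi(\omega h)\big)=|\det h|^{-1}\sum_{z\in\Qq^k}E\big(h;\widehat\Psi(h^{-1}(x-z))\big).
\end{equation}

To truncate this sum we need only a crude estimate. If the finite components of $y$ are values of the $\Psi_\ell$, then $E(h;y)\ll q^{O(1)}\mathrm{Sob}(y_\infty)$. To see this, choose $\gamma_0\in\GL_k(\Qq)$ of polynomial size with $\Psi_q(\eps_k^*\gamma_0h_q)=y_q$, and use \eqref{eis} at $\gamma_0h$. The local Whittaker functions satisfy the usual gauge bounds, uniformly in $\Sigma$ and polynomially in the level, by the invariance of the Kirillov norm and Sobolev's inequality.

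Put $y=h^{-1}(x-z)$. By \eqref{arch}, the terms of \eqref{poisson} with $\|y_\infty\|>p$ are negligible, even after the superposition. For any other nonzero term put $v=\eps_{k+1}+z$. Then $g^{-1}v=\tau^{-1}\kappa^{-1}(\eps_{k+1}-y)$, and therefore
$$\|g^{-1}v\|\ll\prod_\nu|\tau_\nu|^{-1}\max(1,\|y_\nu\|).$$
At $q$, Lemma \ref{local}(2) and \eqref{pattern} give
$$\|y_q\|\leq q^{k-e_1-\dots-e_k}=q^{e_{k+1}+\dots+e_{n-1}}=|\tau_q|,$$
so the factor is at most $1$. It is also at most $1$ at $p$ and outside $T$. It is $O(1)$ at the ramified primes and $O(p)$ at infinity. This proves the claim.

The series $\Theta_{f_0}(g)$ is the sum of the $\vartheta(\gamma g)$ over $\gamma\in(\GL_kN)(\Qq)\backslash P(\Qq)$. It has $q^{O(1)}$ nonzero terms, since the support of $f_0$ has polynomial size. Suppose that $\gamma g$ satisfies \eqref{claim}. Then the mode $\eps_{n-1}^*\gamma$ kills $\gamma^{-1}v$, because $k+1<n-1$.

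Finally, multiplication by $h_\ell$ is a Hecke operator for $\GL_{n-1}$. So $\Theta_u(g)$ is a combination, with coefficients of polynomial size, of the $\Theta_{f_0}(g\beta^{-1})$ with $\beta\in\rK_\ell\diag(\ell,1,\dots,1)\rK_\ell$ and $\ell<2L$. Right translation does not change the modes, and it multiplies $\|g^{-1}v\|$ by at most $\ell$. This proves Proposition \ref{modes}.\qed

\section{Bounding $\mcS$: the last steps}

\subsection{Cauchy--Schwarz}
For rational $v,w$ with $wv=0$, let $v_\ell$ and $w_\ell$ be primitive multiples of $g_\ell^{-1}v$ and $wg_\ell$. Consider the group
$$(1+p\Zz_p\,v_pw_p)\times(1+\Zz_q\,v_qw_q)\subset\rK_p\times\rK_q.$$
Let $Q_w(g)$ be the projector of $\mcV$ onto the sum of the fixed spaces of these groups, over all $v$ with $wv=0$ and $H_g(v)\leq A$.

Take $g\in\mathcal B$ and $w=\eps_n^*$. These groups then lie in the abelian group $U^\circ=\mathrm u(\Zz_p^{n-1}\times\Zz_q^{n-1})$. Neither they nor the set of good modes change when $g$ moves in $gU^\circ$. On this coset, each good mode of $\Theta_u$ transforms by a character trivial on one of the groups. So it is orthogonal there to $\varphi_{(1-Q_w(g))u}$.

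By Proposition \ref{modes} and Lemma \ref{RS}, we may therefore replace $\varphi_u(g)$ in \eqref{period} by $\langle u,Q_w(g)\Phi(g)\rangle$, with a negligible error. Apply Cauchy--Schwarz, divide by $c_u$ and sum over $u$. Bessel's inequality and \eqref{unfold} give
\begin{equation}\label{afterCS}
F|\mcS|^{2k}\ll q^{o(1)}X^kB^{-n}\,\Omega+1,\qquad\Omega=\int_{[G]}\sum_{H_g(w)\ll B}\|Q_w(g)\Phi(g)\|^2dg.
\end{equation}

The trivial bound for $\Omega$ is $B^nF$. To improve it we use the following result, proved in \S\ref{sectrans}. For primitive integer vectors with $wv=0$, write $Z_{v,w}=1+\Fq\,vw\subset\GL_n(\Fq)$.

\begin{proposition}\label{trans}
Let $p$ be odd and let $\xi\in M_n(\mathbf F_p)$ be cyclic. Let $\mcP$ be a set of pairs $(v,w)$ of primitive integer vectors, with entries at most $H\geq n$ in size, such that
$$wv=0,\qquad w\xi v\equiv0\pmod p.$$
Let $\mathcal W$ be the set of $w$ that occur. Suppose that each nonzero quadratic form over $\mathbf F_p$ vanishes on at most $M\geq1$ elements of $\mathcal W$, and that $q\geq H^{Cn}$ for a large absolute constant $C$.

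In a unitary representation of $\GL_n(\Fq)$, let $Q_w$ project onto the sum of the fixed spaces of the $Z_{v,w}$ with $(v,w)\in\mcP$, and let $\Pi_v$ project onto the fixed space of $U_v$. Then for every vector $y$,
$$\sum_{w\in\mathcal W}\|Q_wy\|^2\ll_n\big(M+H^{O(n)}q^{-1}\big)\|y\|^2+|\mathcal W|\sum_v\|\Pi_vy\|^2,$$
where the last sum is over the $v$ occurring in $\mcP$.
\end{proposition}

\subsection{Conclusion}
The integrand of $\Omega$ is right $\rK$-invariant. So we may take $g=g_\infty$ with $|\det g|=1$ and with rows forming a reduced basis. Their lengths $l_i$ satisfy $\prod l_i\asymp1$ and, by transference, $l_i\ll\hgt(g)$. The relevant primitive vectors satisfy
$$w_i\ll B/l_i,\qquad v_i\ll Al_i.$$

In particular there are $O\big(B^n(1+\hgt(g)/B)^{n-1}\big)$ covectors $w$. By Lemma \ref{RS}, the mass of $\|\Phi\|^2$ on $\hgt(g)\geq Y$ is $O(FY^{-n})$, and its total mass is $O(F)$. Summing dyadically, the region $\hgt(g)>p$ contributes $O(B^nFp^{-n})$ to $\Omega$.

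If $\hgt(g)\leq p$, then $w$ lies in a box with $O(B^n)$ points and with all sides $\gg B/p\geq p$. A nonzero quadratic form modulo $p$ vanishes at $M\ll B^n/p$ of these points. All entries of $v$ and $w$ are at most $H=p^{O(n^2)}$.

Decompose $\mcV$ according to the characters $\xi$ of $\rK_p(1)$. On the $\xi$-eigenspace, the group $1+p\Zz_p\,vw$ acts trivially if $w\xi v\equiv0\pmod p$, and it has no fixed vector otherwise. So Proposition \ref{trans} applies to each eigenspace. Summing over $\xi$, integrating, and using Lemma \ref{RS} with $R=A$, we get
$$\Omega\ll B^nF\big(p^{-1}+p^{O(n^3)}q^{-1}\big)\ll B^nF/p,$$
by the choice of $\eta$. Now \eqref{afterCS} gives $|\mcS|^{2k}\ll q^{o(1)}X^k/p$. This is Proposition \ref{main}, subject to Propositions \ref{trans} and \ref{type}.

\section{Vectors fixed by many transvections}\label{sectrans}

This section contains the proof of Proposition \ref{trans}.

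\subsection{Generating a unipotent radical}

\begin{lemma}\label{generate}
Let $\sigma\subset\mcP$ involve at least $C_nM$ distinct covectors, with $C_n$ large. Then there are a subset $I\subset\sigma$ of size $O_n(1)$ and a vector $v$ occurring in $\sigma$ such that every element of $U_v$ is a product of $O_n(1)$ elements of the groups $Z_x$, $x\in I$.
\end{lemma}

\begin{proof}
Keep one pair for each $w$. Choose $V_0\subset\Qq^n$ of minimal dimension such that at least $10^{-\operatorname{codim}V_0}|\sigma|$ pairs have $v\in V_0$. Let $\sigma_0$ consist of these pairs, less the at most $M$ whose $w$ vanishes on $V_0$. For $C_n$ large:
\begin{itemize}
\item[(a)] a covector which is nonzero on $V_0$ kills $v$ for at most $|\sigma_0|/8$ pairs of $\sigma_0$;
\item[(b)] a nonzero vector is killed by $w$ for at most $M\leq|\sigma_0|/8$ pairs of $\sigma_0$.
\end{itemize}
All determinants and pairings below involve integers of size $H^{O(n)}$. So those that are nonzero stay nonzero modulo $q$.

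Suppose that two pairs $(v,w),(v',w')$ of $\sigma_0$ have $wv'\neq0$ and $w'v\neq0$. Their groups generate, in boundedly many steps, the group $\SL_2$ of the plane $\langle v,v'\rangle$, acting trivially on $\ker w\cap\ker w'$. This contains the group of each orthogonal pair in $\langle v,v'\rangle\times\langle w,w'\rangle$. Call a pair \emph{available} if it lies in $\sigma_0$, or if it is obtained in this way and has height $H^{O(1)}$. Its covector is nonzero on $V_0$.

\smallskip
\emph{Case 1: there are available pairs $(v,w)$ and $(v',w')$, one of them in $\sigma_0$, with $wv'=0$ and $w'v\neq0$.} We use the commutator identity
\begin{equation}\label{comm}
[1+v'w',\,1+zvw]=1+z(w'v)\,v'w,
\end{equation}
valid when $wv=w'v'=wv'=0$. It gives us $1+xw$ for all $x$ in the plane $E=\langle v,v'\rangle\subset\Fq^n$.

By (a) and (b) there are $n$ pairs $(v_i,w_i)\in\sigma_0$ with $wv_i\neq0$ and with $w_1,\dots,w_n$ a basis. Choose $0\neq x_i\in E\cap\ker w_i$. Applying \eqref{comm} to $(x_i,w)$ and $(v_i,w_i)$ gives $1+\Fq\,x_iw_i$.

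We may assume that $w_1$ and $w_2$ are independent on $E$. The groups for $i=1,2$ then generate $\SL(E)$, acting trivially on $\ker w_1\cap\ker w_2$. For $i\geq3$, write $w_i=w_i'+\omega_i$ with $w_i'\in\langle w_1,w_2\rangle$ and $\omega_i|_E=0$. Since $1+\Fq\,x_iw_i'\subset\SL(E)$, we obtain $1+\Fq\,x_i\omega_i$, and by conjugation $1+E\omega_i$. The $\omega_i$ form a basis of $E^\perp$. So we have generated $U_x$ for every nonzero $x\in E$, in $O_n(1)$ steps.

\smallskip
\emph{Case 2: there are no such pairs.} Fix $(v_1,w_1)\in\sigma_0$, and let $\sigma_1$ consist of the pairs of $\sigma_0$ with $wv_1\neq0$. Then $|\sigma_1|>M$. For these pairs $w_1v\neq0$ as well, so $v$ has a rational multiple $\tilde v$ with $w_1\tilde v=-wv_1$.

Let $(v,w),(v',w')\in\sigma_1$, and put $\alpha=w\tilde v'$ and $\beta=-wv_1$. The pair $(\alpha v_1+\beta\tilde v',\,\alpha w_1+\beta w')$ is available, and $w$ kills its vector. Therefore its covector kills $\tilde v$, which says that
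$$w\tilde v'=-w'\tilde v.$$
The covectors of $\sigma_1$ span, by (b). It follows that $\tilde v=J\,{}^tw$ on $\sigma_1$, for a nonzero antisymmetric rational matrix $J$.

Scale $J$ to be integral and primitive. Then $J\,{}^tw$ is an integer multiple of $v$, so the quadratic form $w\xi J\,{}^tw$ vanishes modulo $p$ on $\sigma_1$. As $|\sigma_1|>M$, it vanishes identically, that is, $\xi J\equiv J\,{}^t\xi$.

Let $\omega$ be a cyclic covector for $\xi$. In the basis $\omega\xi^i$, the form $J$ has matrix $(\omega\xi^{i+j}J\,{}^t\omega)_{i,j}$, which is symmetric as well as antisymmetric. So $J\equiv0\pmod p$, a contradiction. Thus Case 2 does not occur.
\end{proof}

\subsection{Almost commuting projectors}
Let $\Pi_x$ be the projector onto the fixed space of $Z_x$. For any two groups of transvections over $\Fq$,
\begin{equation}\label{almost}
\|\Pi_x\Pi_{x'}-\Pi_{x'}\Pi_x\|\ll q^{-1/2}.
\end{equation}
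Indeed, if the groups do not commute, they generate a Heisenberg group of order $q^3$ or a copy of $\SL_2(\Fq)$. In each irreducible representation of dimension greater than one we have $\|\Pi_x\Pi_{x'}\|\leq q^{-1/2}$. For the Heisenberg group this is the angle between a point mass and a constant function. For $\SL_2$ it is the evaluation of the standard intertwining operator by Gauss sums.

Let $m=|\mcP|\leq H^{O(n)}$, order $\mcP$, and assume $\|y\|=1$. For $\sigma\subset\mcP$, let $E_\sigma$ be the ordered product of the $\Pi_x$ for $x\in\sigma$ and the $1-\Pi_x$ for $x\notin\sigma$. The map $y\mapsto(E_\sigma y)_\sigma$ is a composite of $m$ isometries, so $\sum_\sigma\|E_\sigma y\|^2=1$. Moving an operator $Y$ through these isometries one at a time gives
\begin{equation}\label{move}
\sum_\sigma\|(YE_\sigma-E_\sigma Y)y\|^2\ll m^2\max_x\|Y\Pi_x-\Pi_xY\|^2,\qquad\sum_\sigma\|(\Pi_x-1_{x\in\sigma})E_\sigma y\|^2\ll\frac{m^2}q.
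\end{equation}

For fixed $w$ the groups $Z_{v,w}$ commute, so $Q_w=1-\prod_v(1-\Pi_{v,w})$. By \eqref{almost} and \eqref{move},
$$\|Q_wy\|^2\ll\sum_{\sigma\text{ involving }w}\|E_\sigma y\|^2+m^4/q.$$
Sum over $w$. The sets $\sigma$ involving fewer than $C_nM$ covectors contribute $O(M)$. For any other $\sigma$, Lemma \ref{generate} and the triangle inequality give
$$\|E_\sigma y\|^2\ll\sum_v\|\Pi_vE_\sigma y\|^2+\sum_{x\in\sigma}\|(1-\Pi_x)E_\sigma y\|^2.$$
Each $\Pi_v$ is a product of $n-1$ projectors to which \eqref{almost} applies. By \eqref{move}, the sum of the right-hand side over all $\sigma$ is $\ll\sum_v\|\Pi_vy\|^2+m^3/q$. Each $\sigma$ is counted at most $|\mathcal W|$ times, and Proposition \ref{trans} follows.\qed

\section{The rectangular unipotent representation}\label{sectype}

This section contains the proof of Proposition \ref{type}. Let $w_0$ be the long Weyl element and $\mathrm B$ the Borel subgroup.

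\subsection{Reduction to one tempered representation}
Let $\pi^0$ be any tempered unramified representation with the same central character as $\pi_q$. Realize both on $L^2(N_{n-1}\backslash\GL_{n-1},\psi)$, where $ZP$ acts in the same way for both.

Let $\Gamma_\pi$ send the Kirillov function of $W$ to that of $g\mapsto W(w_0\,{}^tg^{-1})$. After conjugation by $\Gamma_\pi$, the group ${}^tP$ acts by formulas independent of the representation. By the local functional equation for $\GL_n\times\GL_{n-1}$ \cite{JPSS} and the Whittaker--Plancherel theorem \cite{De}, the operator $\Gamma_{\pi^0}^{-1}\Gamma_{\pi_q}$ is the spectral multiplier
$$\gamma(\tfrac12,\pi_q\times\sigma,\psi)\big/\gamma(\tfrac12,\pi^0\times\sigma,\psi),\qquad\sigma\text{ tempered on }\GL_{n-1}(\Qq_q).$$
The two $\epsilon$-factors agree, and the $L$-factors are $1+O(q^{-1/(n^2+1)})$ by \eqref{LRS}.

Every $g$ is a product of boundedly many elements of $ZP$ and ${}^tP$. Hence $\|\pi_q(g)-\pi^0(g)\|=o(1)$, uniformly in $g$. The operator $\int_{\rK_q}\pi_q(\kappa)\pi^0(\kappa)^{-1}d\kappa$ is therefore $1+o(1)$, and it intertwines the two actions of $\rK_q$. It carries a space satisfying Proposition \ref{type} for $\pi^0$ to one for $\pi_q$. So it suffices to treat a single $\pi^0$ of our choice.

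\subsection{A computation over $\Fq$}
Let $\mathcal H$ be the space of functions on $\mathrm B(\Fq)\backslash G(\Fq)$, with the probability measure. We use the following facts \cite{GP,Mac}. The constituents $\rho_\mu$ of $\mathcal H$ are indexed by the partitions $\mu$ of $n$, with $\rho_{(n)}$ trivial, and have multiplicity at most $n!$. Put $\mathfrak n(\mu)=\sum(i-1)\mu_i$, and let $\mu'$ be the conjugate partition. Then $\dim\rho_\mu$ is a monic polynomial in $q$ of degree $\binom n2-\mathfrak n(\mu')$. The Hecke operator $T_{w_0}$ is self-adjoint. By Springer's theorem \cite[Theorem 9.2.2]{GP}, its square acts on the $\rho_\mu$-isotypic part by $q^{\binom n2+\mathfrak n(\mu')-\mathfrak n(\mu)}$.

Let $a=a(e)$. The character $\theta(x)=\psi(axa^{-1})$ of $N(\Fq)$ is nontrivial exactly on the simple roots of the Levi subgroup $\mathrm M=\GL_d^{\,r}$. Let $\phi_1\in\mathcal H$ be supported on the big cell, with $\phi_1(w_0x)=\theta(x)$. Let $\mathrm{pr}_\mu$ be the isotypic projectors.

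\begin{lemma}\label{finite}
For $\mu_0=(r^d)$ we have $\|\mathrm{pr}_{\mu_0}\phi_1\|^2=(1+O(1/q))\|\phi_1\|^2$.
\end{lemma}

\begin{proof}
Define $\phi_0$ in the same way on the cell of the long element of $\mathrm M$. It lies in the Steinberg representation of $\mathrm M(\Fq)$, inside $\operatorname{Ind}\mathrm{St}_{\mathrm M}\subset\mathcal H$, and $T_{w_0}\phi_0=\pm\phi_1$.

By Schur's lemma, $\|\mathrm{pr}_\mu\phi_0\|^2$ is proportional to $m_\mu\dim\rho_\mu$, where $m_\mu$ is the multiplicity of $\rho_\mu$ in $\operatorname{Ind}\mathrm{St}_{\mathrm M}$. This is the Kostka number $K_{\mu',(d^r)}$, which is nonzero exactly when $\mu\leq\mu_0$ in the dominance order. Hence $\|\mathrm{pr}_\mu\phi_1\|^2$ is proportional to $m_\mu q^{-\mathfrak n(\mu)}(1+O(1/q))$. The lemma follows because $\mathfrak n(\mu)>\mathfrak n(\mu_0)$ for $\mu<\mu_0$.
\end{proof}

\subsection{The Jacquet integral}
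In the induced model of $\pi^0$, the $\rK_q(1)$-fixed vectors form the space $\mathcal H$. Let $\mcV_q$ be its $\rho_{\mu_0}$-isotypic part. Since $\mathfrak n(\mu_0')=n(r-1)/2$, it has dimension $\asymp q^{kn/2}$. By the branching rule, the $U_x$-fixed vectors of $\rho_{\mu_0}$ form the representation of $\GL_{n-1}(\Fq)$ attached to $(r^{d-1},r-1)$, of dimension $\asymp q^{kn/2-k}$. This gives the first two bounds.

Let $\phi=\mathrm{pr}_{\mu_0}\phi_1$, and let $\phi_z$ be the corresponding vector when $\pi^0$ has Satake parameters $z$. Its Jacquet integral $W$ has Kirillov norm $\asymp\|\phi\|\asymp1$, as one sees by comparing the two invariant norms on the spherical vector \cite{CS}. Moreover
$$|W(a)|=\Delta_n^{1/2}(a)\Big|\int_{N(\Qq_q)}\phi_z(w_0x)\,\overline{\psi(axa^{-1})}\,dx\Big|.$$
The integral stabilizes on a large compact subgroup, uniformly in $z$.

Average it over all unitary $z$ with the prescribed product. Only those $x$ with $w_0x\in N\rK_q$ survive, that is, $x\in N(\Zz_q)$. So the average is $\langle\phi,\phi_1\rangle/\|\phi_1\|^2$, which is $1+O(1/q)$ by Lemma \ref{finite}. We may therefore choose $\pi^0$ so that $|W(a)|^2\gg\Delta_n(a)$.

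The sum of $|W(a\kappa)|^2$ over an orthonormal basis of $\mcV_q$ does not depend on $\kappa\in\rK_q$. Integrating over $N_{n-1}\backslash N_{n-1}a\GL_{n-1}(\Zz_q)$ and using \eqref{pattern},
$$\sum_W\|W^\flat\|^2\gg\Delta_n(a)\Delta_{n-1}(a)^{-1}=|\det a|=q^{kn/2}.$$
This proves Proposition \ref{type}, and with it Theorems \ref{thmmoment} and \ref{thmK}.\qed

\section{Some applications}\label{secspecial}

\subsection{The case of $\GL_3\times\GL_2$}

\begin{corollary}
There is an absolute $\delta>0$ such that, for $\varphi$ and $f$ as in \eqref{LMSbound}, every prime $q$ and every $K:\Zz/q\Zz\to\Cc$,
$$\sum_{r,m}\lambda_\varphi(r,m)\lambda_f(m)K(mr^2)V\Big(\frac{mr^2}X\Big)\ll_{\varphi,f,V}\|K\|_2X^{1/2}q^{3/2-\delta/2}.$$
Moreover $\sum_{\chi\bmod q}|L(\varphi\times f\times\chi,\frac12)|^2\ll_{\varphi,f}q^{3-\delta}$.
\end{corollary}

\begin{proof}
By Kim and Shahidi \cite{KS}, $\varphi\times f$ is automorphic on $\GL_6$. In level one it is cuspidal unless $\varphi=\mathrm{Sym}^2f$ \cite{RW}. In the cuspidal case our theorems apply with $d=2$ and $r=3$.

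In the remaining case the $L$-function is $L(\mathrm{Sym}^3f\times\chi,s)L(f\times\chi,s)$. Use the large sieve for the first factor and the subconvex bound of \cite{FKM} for the second. The bound for general $K$ follows from the second moment as before.
\end{proof}

\subsection{Arithmetic progressions}
Let $\pi$ and $\delta$ be as in Theorem \ref{thmmoment}. Orthogonality and Mellin inversion give
$$\sum_{\substack{a\bmod q\\(a,q)=1}}\Big|\sum_{m\equiv a\bmod q}\lambda(m)V\Big(\frac mX\Big)\Big|^2\ll Xq^{n/2-1-\delta}.$$
So almost every class has a power saving over $X/q$ when $q\leq X^{2/(n-\delta)}$. The large sieve stops at $X^{2/n}$, which is $X^{1/3}$ for $\GL_3\times\GL_2$.

For the coefficients $1*\lambda$ of $\zeta(s)L(\pi,s)$ we obtain a result in every class. Here the degree is $D=n+1$, and the functional equation with Deligne's bound gives the level of distribution $2/(D+1)$. For $\pi$ on $\GL_3$, and in particular for symmetric squares, the problem of passing this level is studied in \cite{KLM}.

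\begin{corollary}
For $q$ prime and $(a,q)=1$,
$$\sum_{m\equiv a\bmod q}(1*\lambda)(m)V\Big(\frac mX\Big)-\frac1{q-1}\sum_{(m,q)=1}(1*\lambda)(m)V\Big(\frac mX\Big)\ll X^{1/2}q^{n/4-1/2-\delta/2+o(1)}.$$
In particular, $1*\lambda$ has level of distribution at least $2/(D+1-2\delta)>2/(D+1)$ to prime moduli.
\end{corollary}

\begin{proof}
The left-hand side is
$$\frac1{q-1}\sum_{\chi\neq\chi_0}\overline\chi(a)\,\frac1{2\pi i}\int_{(1/2)}L(\chi,s)L(\pi\times\chi,s)\widetilde V(s)X^s\,ds,$$
where $\widetilde V$ is the Mellin transform of $V$. Apply Cauchy--Schwarz, Theorem \ref{thmmoment}, and the bound $\sum_\chi|L(\chi,s)|^2\ll(q|s|)^{1+o(1)}$.
\end{proof}

\end{document}
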